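\documentclass{amsart}
\usepackage{amssymb}
\newfont{\cyr}{wncyr10}
\newcommand{\Sha}{\mbox{\cyr Sh}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}
\title[Uniform bounds for Mordell--Weil growth]
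{Vanishing $p$-adic heights and uniform bounds for Mordell--Weil growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conjectures of Mazur predict that the Mordell--Weil rank of an abelian
variety $A$ grows slowly, if at all, in a $\mathbf Z_p$-extension of a
number field $F$. We prove that the rank at the $n^{\mathrm{th}}$ layer is at
most $3gd(3d-2)p^n+O(1)$, where $g=\dim A$ and $d=[F:\mathbf Q]$. No
hypothesis is made on $A$, on $p$, or on the $\mathbf Z_p$-extension. When
$F$ is a CM field and $A$ is ordinary above $p$, we show that a generic
character of the anticyclotomic tower, or of the compositum of all
$\mathbf Z_p$-extensions, occurs in the Mordell--Weil group at most $24g$
times, whatever the degree of $F$. From this we deduce that finiteness of
Shafarevich--Tate groups forces the Selmer group to be cotorsion over almost
all $\mathbf Z_p$-extensions of an explicit cyclotomic layer of $F$.
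The proofs play the generic vanishing of $p$-adic heights against
$p$-adic transcendence theory.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction and Notation}

Let $p$ be a prime, possibly equal to $2$. All number fields are subfields
of $\Qb$, and we fix an embedding $\Qb\subset\Qb_p$. We write $G_F$ for
the absolute Galois group of $F$ and $V_p$ for the rational Tate module.
Galois cohomology is always continuous cohomology.

Let $A$ be an abelian variety of dimension $g$ over a number field $F$ of
degree $d$. If $\theta:G_F\to\Qb^\times$ is a character of finite order,
$m(A,\theta)$ is the dimension of the $\theta$-eigenspace of
$A(\Qb)\otimes\Qb$. We denote by $A_\theta$ the twist $A\otimes\Z[\theta]$
of \cite{mrs}, with $G_F$ acting on the ring of values $\Z[\theta]$ through
$\theta$. This is an abelian variety over $F$ with an action of
$\Z[\theta]$, its Tate module is $V_pA\otimes_\Q\Q(\theta)$, and
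\begin{equation}\label{twist}
\dim A_\theta=[\Q(\theta):\Q]\cdot g\qquad\quad
\rank A_\theta(F)=[\Q(\theta):\Q]\cdot m(A,\theta).
\end{equation}
If $F_\infty/F$ is a $\Z_p$-extension with layers $F_n$ of degree $p^n$, we
call $\limsup_n p^{-n}\rank A(F_n)$ the \emph{growth number} of $A$.

For ordinary $A$, Howard \cite{howard}, extending work of Perrin-Riou
\cite{perrin-riou}, showed that the common kernel of the derived $p$-adic
heights has dimension equal to the Iwasawa corank $e_\infty$ of the Selmer
group over $F_\infty$. Thus rapid growth of the rank forces $p$-adic
heights to degenerate. Our purpose is to use transcendence theory to limit
such degeneration in the higher layers, and so to bound the growth number
in terms of $g$ and $d$ alone.

Section \ref{transcendence} contains the transcendence theorem we need. It
is a $p$-adic form of a theorem of Waldschmidt \cite{waldschmidt}, and we
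include a proof only for the reader's convenience.

In Section \ref{null} we bound the rank of an abelian variety whose
$p$-adic height vanishes identically. The idea of studying $p$-adic heights
through transcendence on extensions by $\Gm$ goes back to Bertrand
\cite{bertrand}. A height can vanish identically for reasons of symmetry,
and an action of roots of unity is used to exclude this.

In Section \ref{deformation} we show that the height vanishes when Kummer
classes lift to a first order deformation. In Section \ref{families} we
show that they do lift at the generic member of any family of twists. The
latter argument is modelled on the generic vanishing theorem of Green and
Lazarsfeld \cite{green-lazarsfeld}.

The main results, together with their relation to earlier work, are in
Section \ref{growth}, which can be read first. Theorem \ref{main} and
Corollary \ref{growth number}(a) give the uniform bound, and Theorem
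\ref{cm} gives a bound independent of $d$ over CM fields. These are
unconditional. Theorem \ref{cotorsion} is a generic form of Mazur's
cotorsion conjecture, and assumes finiteness of Shafarevich--Tate groups.
We do not obtain the exact growth numbers predicted by Mazur, nor the
nondegeneracy of any height pairing.


\section{Algebraic points in $p$-adic subgroups}
\label{transcendence}

Let $\cG$ be a semi-abelian variety of dimension $\delta$ over a number
field $k$, and let $k_v$ be the closure of $k$ in $\Qb_p$. After enlarging
$k$, we may fix a projective compactification
$\overline{\cG}\subset\mathbf P^N$ to which the translation action of $\cG$
extends. For fixed $y_1,\dots,y_\ell\in\cG(k)$, the logarithmic Weil height
then satisfies
\begin{equation}\label{height bound}
h(a_1y_1+\dots+a_\ell y_\ell)\ll 1+\max a_i^2\qquad(a_i\in\Z).
\end{equation}
Both facts are proved in \cite{serre}. The following zero estimate is of the
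type introduced by Masser and W\"ustholz \cite{masser-wustholz}, and we
follow the argument of Philippon \cite{philippon}.

\begin{Lem}\label{zero estimate}
Let $\Omega\subset\cG(\Qb)$ be a finite set containing $0$. Suppose that a
form $P$ of degree $D$ vanishes at all sums of $\delta$ elements of
$\Omega$, but not identically on $\cG$. Then there is a connected algebraic
subgroup $\cH\ne\cG$ over $\Qb$ such that $\Omega$ meets at most
$\deg(\overline{\cG})\cdot D^{\delta-\dim\cH}$ cosets of $\cH$.
\end{Lem}
\begin{proof}
Let $Z_i$ be the set of $x\in\cG$ such that
$P(x+\omega_1+\dots+\omega_i)=0$ for all $\omega_j\in\Omega$. Then
$Z_0\supset\dots\supset Z_\delta\ni0$ and $\dim Z_0<\delta$, so
$\dim Z_i=\dim Z_{i+1}$ for some $i<\delta$. Choose a component $Z$ of
$Z_{i+1}$ of this dimension, and put
$$Z'=\{x\in\cG\mid x+Z\subset Z_i\}\supset\Omega.$$
For $x\in Z'$ the translate $x+Z$ is one of the finitely many components of
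$Z_i$. Hence $Z'$ is a finite union of cosets of the identity component
$\cH\neq\cG$ of the stabilizer of $Z$.

The set $Z'$ is cut out in $\cG$ by translates of the divisor $P=0$ on
$\overline{\cG}$. Since $\cG$ is connected, each translate is numerically
equivalent to $D$ times a hyperplane section. Intersect these divisors one at
a time. By B\'ezout's theorem the sum of $\deg(C)D^{\dim C}$ over the
components $C$ of the intersection never increases, and so it remains at
most $\deg(\overline{\cG})D^\delta$. The closure of each coset in $Z'$ is a
component of the full intersection, and the lemma follows.
\end{proof}

\begin{Thm}\label{subgroup theorem}
Let $Y\subset\cG(k)$ be a finitely generated group contained in a compact
subgroup of $\cG(k_v)$. Suppose that $\log Y$ lies in a subspace of
$\Lie(\cG)\otimes_k\Qb_p$ of codimension $c>0$. Then there is a connected
algebraic subgroup $\cH\neq\cG$ over $\Qb$ such that
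$$\rank(Y/Y\cap\cH)\le\frac{2(\delta-c)}{c}\cdot\dim(\cG/\cH).$$
\end{Thm}
\begin{proof}
We use an interpolation determinant, as in \cite{laurent}. Put
$n=\delta-c$, so that $\log Y$ lies in a $k_v$-subspace of dimension $n$.
If $n=0$ then $Y$ is finite and we take $\cH=0$. Suppose $n>0$ and that the
theorem fails. Then for some $\mu>2n/c$ we have
$\rank(Y/Y\cap\cH)\ge\mu\dim(\cG/\cH)$ for every connected $\cH$.

Choose coordinates in which the origin of $\cG$ is $(1:0:\dots:0)$, and put
$f_i=x_i/x_0$. Take a sufficiently small basis of our $n$-dimensional
subspace, and identify the lattice it spans with $\cO_{k_v}^n$. Then $\exp$
is defined on this lattice, and every monomial $f$ in the $f_i$ has an
expansion
\begin{equation}\label{taylor}
f(\exp z)=\sum_\alpha c_\alpha z^\alpha\qquad\quad
c_\alpha\in p^{|\alpha|}\cO_{k_v}.
\end{equation}
Replacing $Y$ by a subgroup of finite index, we may assume
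$Y\subset\exp(\cO_{k_v}^n)$.

Fix generators $y_i$ of $Y$. Let $D$ be large, let $S$ be the least integer
with $S^\mu>\deg(\overline{\cG})D$, and let $\Omega$ be the set of
$\sum a_iy_i$ with $0\le a_i\le S$. This set meets at least
$S^{\mu\dim(\cG/\cH)}$ cosets of each connected $\cH$. By Lemma
\ref{zero estimate}, a form of degree $D$ which vanishes at all sums of
$\delta$ elements of $\Omega$ vanishes on $\cG$.

Choose monomials $\phi_1,\dots,\phi_M$ forming a basis for the
functions on $\cG$ which are polynomials of degree at most $D$ in the $f_i$,
so that $M\asymp D^\delta$. By the last paragraph there are points
$\omega_1,\dots,\omega_M$, each a sum of $\delta$ elements of $\Omega$, for
which $\Delta=\det(\phi_i(\omega_j))\in k$ is nonzero. The product formula
and (\ref{height bound}) give
$$\mathrm{ord}_p\Delta\ll h(\Delta)\le\log M!+D\sum_jh(\omega_j)
\ll MD^{1+2/\mu}.$$
On the other hand, insert (\ref{taylor}) into each row and expand by
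multilinearity. A term in which two rows use the same exponent $\alpha$ is
zero. Therefore $\mathrm{ord}_p\Delta$ is at least the smallest possible
sum of the degrees of $M$ distinct monomials in $n$ variables, which is
$\gg M^{1+1/n}\asymp MD^{1+c/n}$. As $c/n>2/\mu$, the two estimates are
incompatible for large $D$.
\end{proof}


\section{Abelian varieties with vanishing height}
\label{null}

Let $B$ be an abelian variety over a number field $k$, and let $\cG$ be an
extension of $B$ by a split torus $T$. For each finite place $v$ the group
$\cG(k_v)$ has a largest compact subgroup $K_v$, which is open. We call a
point of $\cG(k)$ \emph{integral} if it lies in every $K_v$, and write
$\cG(k)^\circ$ for the group of integral points. Homomorphisms of
semi-abelian varieties preserve integrality.

\begin{Lem}\label{integral}
The group $\cG(k)^\circ$ is finitely generated, and its image in $B(k)$ has
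finite index.
\end{Lem}
\begin{proof}
The kernel of $\cG(k)^\circ\to B(k)$ is a product of copies of
$\cO_k^\times$, which proves the first claim. The image of $K_v$ in the
compact group $B(k_v)$ is open, and is all of $B(k_v)$ for almost all $v$.
Thus every point of $B(k)$ has a multiple which lifts to each $K_v$. By
Hilbert's Theorem 90 this multiple also lifts to some $y\in\cG(k)$, and
$y\in K_v$ for almost all $v$. The differences between $y$ and the local
lifts form an idele of $T$. By finiteness of the class number, a multiple
of $y$ differs from an integral point by an element of $T(k)$.
\end{proof}

Now fix a subfield $k_0\subset k$ and put $e=[k:k_0]$. The $p$-adic
logarithm of $\Res_{k/k_0}\cG$ is a homomorphism
$$\log:\cG(k)^\circ\to\Lie(\cG)\otimes_{k_0}\Qb_p.$$

\begin{Def}\label{null def}
We say that $B$ is \emph{null over $k_0$} if there is a nonzero linear form
on $\Lie(\Gm)\otimes_{k_0}\Qb_p=k\otimes_{k_0}\Qb_p$ which, for every
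extension $\cG$ of $B$ by $\Gm$ over $k$, extends to a linear form on
$\Lie(\cG)\otimes_{k_0}\Qb_p$ vanishing on $\log\cG(k)^\circ$.
\end{Def}

In the $p$-adic version of Bloch's construction \cite{bloch}, the height of
$P\in B(k)$ against the class of $\cG$ in $B^\vee(k)$ is obtained by
evaluating such an extended linear form on the logarithm of an integral lift
of $P$. The definition therefore says that some $p$-adic height pairing
vanishes identically. We will not need this interpretation.

If $B$ is null over $k_0$, then so is every abelian subvariety $B'$. To see
this, choose $\pi:B\to B'$ restricting to an isogeny of $B'$. If $\cG'$ is an
extension of $B'$ by $\Gm$, then the restriction of $\pi^*\cG'$ to $B'$ maps
to $\cG'$ by an isogeny which is the identity on $\Gm$. An isogeny identifies
the Lie algebras and, after tensoring with $\Q$, the integral points.

\begin{Thm}\label{null bound}
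Let $\zeta$ be a root of unity, and suppose that $\cO=\Z[\zeta]$ acts on $B$
over $k$. Assume that
\begin{enumerate}
\item $B$ is null over $k_0$,
\item there is a finite Galois extension $k'/k_0$ containing $k$ such that,
for distinct $k_0$-embeddings $\sigma,\sigma':k\to k'$, there is no nonzero
$\cO$-linear homomorphism $B^\sigma\to B^{\sigma'}$ defined over $k'$.
\end{enumerate}
Then $\rank B(k)\le 3e(3e-2)\dim B$.
\end{Thm}
\begin{proof}
Both hypotheses pass to $\cO$-stable subvarieties, and both sides of the
inequality are additive. By Poincar\'e reducibility we may therefore assume
that $B\neq0$ has no $\cO$-stable abelian subvarieties over $k$ other than
$0$ and $B$.

The same is then true of $B_0=\Res_{k/k_0}B$ over $k_0$. Indeed, over $k'$
we have $B_0=\prod_\sigma B^\sigma$, and an $\cO$-stable subvariety is the
image of an $\cO$-linear endomorphism. By (b) it is a product of
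subvarieties of the $B^\sigma$. If it is defined over $k_0$, these
are the conjugates of a single $\cO$-stable subvariety of $B$ defined over $k$.

Put $b=\dim B$. We may assume that $\rank B^\vee(k)=\rank B(k)$ is at
least $2b$. Since $\Q(\zeta)$ acts on the rational homology of $B$, its
degree divides $2b$, and we may choose a torsion-free $\cO$-stable subgroup
$X\subset B^\vee(k)$ of rank exactly $2b$. Let
$$0\to\Hom(X,\Gm)\to\cG\to B\to0$$
be the extension whose pushout along each $\xi\in X$ has class $\xi$. By
functoriality, $\zeta$ lifts to an automorphism of $\cG$. There is no
nontrivial character of $\cG$ over $\Qb$, because its restriction to the
torus would be a nonzero $\xi\in X$ with split pushout. The same applies to
the conjugates of $\cG$, and hence to $\cG_0=\Res_{k/k_0}\cG$.

We apply Theorem \ref{subgroup theorem} to $\cG_0$, which has dimension
$\delta=3be$, and to $Y=\cG(k)^\circ\subset\cG_0(k_0)$. Pushing out along the
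elements of a basis of $X$ and using (a), we obtain $2b$ linear forms which
vanish on $\log Y$. They are independent, since their restrictions to the
Lie algebra of the torus are. Thus we may take $c=2b$, and
$2(\delta-c)/c=3e-2$. For a connected algebraic subgroup $\cH$ of $\cG_0$
over $\Qb$, put
$$\Phi(\cH)=\rank(Y\cap\cH)-(3e-2)\dim\cH.$$
The conclusion of Theorem \ref{subgroup theorem} is that
$\Phi(\cH)\ge\Phi(\cG_0)$ for some $\cH\neq\cG_0$.

Among the subgroups which maximize $\Phi$, let $\cH_0$ have least dimension.
Then $\cH_0\neq\cG_0$. The inequality
$$\Phi(\cH_0+\cH)+\Phi\big((\cH_0\cap\cH)^0\big)\ge\Phi(\cH_0)+\Phi(\cH)$$
shows that $\cH_0$ is contained in every other maximizer, and so is unique.
The function $\Phi$ is invariant under $G_{k_0}$ and under $\zeta$, and so
$\cH_0$ is stable under both. Its image in $B_0$ is therefore $0$ or $B_0$.
In the second case $\cG_0/\cH_0$ would be a nontrivial torus, which is
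impossible. Hence $\cH_0$ maps to zero in $B_0$, and Lemma \ref{integral}
together with $\Phi(\cH_0)\ge\Phi(\cG_0)$ gives
$$\rank B(k)\le\rank(Y/Y\cap\cH_0)\le(3e-2)\delta=3e(3e-2)b.$$
\end{proof}

\begin{Rem}
The need for a hypothesis such as (b) can be seen from the anticyclotomic
height of an elliptic curve $E_{/\Q}$ over an imaginary quadratic field. This
height vanishes identically on $E(\Q)$, whatever the rank. It is the
phenomenon which makes the derived heights of \cite{howard} necessary.
\end{Rem}


\section{Heights and first order deformations}
\label{deformation}

Let $\lambda:G_k\to\Q_p$ be a continuous homomorphism. For a $p$-adic
representation $U$ of $G_k$, let $U_\lambda$ denote
$U\otimes\Q_p[\eps]/(\eps^2)$, with $x\in G_k$ acting as
$(1+\eps\lambda(x))x$. Setting $\eps=0$ gives a map $U_\lambda\to U$.

The composition of $\lambda$ with the reciprocity map on
$(\cO_k\otimes\Z_p)^\times$ is $\lambda_p\circ\log$ for a unique linear form
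$\lambda_p$ on $k\otimes\Q_p$. By class field theory,
$\lambda\mapsto\lambda_p$ is an isomorphism from $\Hom(G_k,\Q_p)$ to the
space of forms vanishing on the logarithms of the global units. If $k$ is a
CM field with maximal totally real subfield $k^+$, we call $\lambda$
\emph{anticyclotomic} if complex conjugation takes it to $-\lambda$. The
corresponding $\lambda_p$ are exactly the forms vanishing on
$k^+\otimes\Q_p$.

From now on $U=V_pB^\vee$, and a \emph{Kummer class} is an element of the
image of $B^\vee(k)\to H^1(k,U)$.

\begin{Prop}\label{lifting}
Suppose that $\lambda\neq0$ and that every Kummer class lifts to
$H^1(k,U_\lambda)$. Then $B$ is null over $\Q$.
\end{Prop}
\begin{proof}
Let $\cG$ be an extension of $B$ by $\Gm$. Put $W=V_p\cG$ and
$M=\Hom(W,\Q_p(1))$. The class of the extension
$$0\to U\to M\to\Q_p\to0$$
is, up to sign, the Kummer class of $\cG\in B^\vee(k)$. Choose a cocycle
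$a+\eps a'$ representing a lift of this class to $H^1(k,U_\lambda)$. Then
$a(x)=xt-t$ for some $t\in M$ lifting $1$, and
$$a'(xx')=a'(x)+xa'(x')+\lambda(x)\,xa(x').$$
It follows by direct substitution that
\begin{equation}\label{lambda lift}
\tilde\lambda(x)=\lambda(x)\,xt-a'(x)
\end{equation}
is a cocycle with values in $M$. Its image in $H^1(k,\Q_p)$ is $\lambda$.

For each finite place $v$, define $\psi_v:K_v\to\Q_p$ by pairing
$\tilde\lambda$ with the Kummer map $\cG(k_v)\to H^1(k_v,W)$ under local
duality. A nonzero multiple of $\tilde\lambda$ takes values in a lattice, so
the $\psi_v$ take values in a fixed subgroup $p^{-j}\Z_p$. If $v\nmid p$ then
$K_v$ has a $p$-divisible subgroup of finite index, and so $\psi_v=0$.
If $v\mid p$ then $\psi_v$ is a $\Q_p$-linear function of the logarithm.
Thus $\sum_{v\mid p}\psi_v=\psi_\lambda\circ\log$ for a linear form
$\psi_\lambda$ on $\Lie(\cG)\otimes_\Q\Q_p$. By local class field theory, and
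with a suitable normalization of the sign of the pairing, $\psi_\lambda$
extends $\lambda_p\ne0$. The archimedean places contribute nothing with
$\Q_p$-coefficients, and so the global reciprocity law shows that
$\psi_\lambda$ vanishes on $\log\cG(k)^\circ$.
\end{proof}

Suppose that $B$ has potentially good ordinary reduction at a place
$v\mid p$. There is then an exact sequence of $G_{k_v}$-modules
$$0\to U^+\to U\to U^-\to0$$
in which $U^+$ is the Tate module of the formal group. The quotient $U^-$ is
potentially unramified, and $H^0(k_v,U^-)=0$ by the Weil bounds. A subgroup
of finite index in $B^\vee(k_v)$ lies in the formal group, and the local
Euler characteristic formula gives
$\dim H^1(k_v,U^+)=[k_v:\Q_p]\dim B$. Hence the local Kummer map identifies
\begin{equation}\label{ordinary kummer}
\big(\varprojlim B^\vee(k_v)/p^n\big)\otimes\Q_p
=\ker\big(H^1(k_v,U)\to H^1(k_v,U^-)\big).
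\end{equation}

\begin{Prop}\label{ordinary lifting}
Let $k$ be a CM field, and suppose that $B$ has potentially good ordinary
reduction at all $v\mid p$. Suppose that for every anticyclotomic $\lambda$,
every Kummer class has a lift to $H^1(k,U_\lambda)$ which is trivial in
$H^1(k_v,U^-_\lambda)$ for all $v\mid p$. Then $B$ is null over $k^+$.
\end{Prop}
\begin{proof}
Keep the notation of the previous proof, and fix $v\mid p$. By
(\ref{ordinary kummer}) the map $M/U^+\to\Q_p$ has a $G_{k_v}$-equivariant
section, which is unique because $H^0(k_v,U^-)=0$. Let $M^+\subset M$ be the
preimage of this section, so that $M/M^+\cong U^-$.

Let $\lambda$ be anticyclotomic and take $a+\eps a'$ as in the hypothesis.
There are $u,u'\in U$ such that for $x\in G_{k_v}$ we have, modulo $U^+$,
$$a(x)\equiv xu-u\qquad\quad a'(x)\equiv xu'-u'+\lambda(x)\,xu.$$
The first congruence shows that $t-u\in M^+$. The second, with
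(\ref{lambda lift}), then gives $\tilde\lambda(x)\equiv u'-xu'$ modulo
$M^+$. Thus $\tilde\lambda$ comes locally from $H^1(k_v,M^+)$. It is
therefore orthogonal to $H^1(k_v,W^+)$, where $W^+\subset W$ is the
annihilator of $M^+$.

The subspace $W^+$ meets $\Q_p(1)$ trivially, and maps isomorphically onto
the Tate module of the formal group of $B$. The exact functor
$D_{\mathrm{dR}}/\mathrm{Fil}^0$ takes $W$ to $\Lie(\cG)\otimes_kk_v$, and so
takes $W^+$ to a $k_v$-subspace $L_v$ complementary to $\Lie(\Gm)$. The
Bloch--Kato exponential is functorial, and its composition with $\log$ is
the Kummer map. (This is Example 3.10.1 of \cite{bloch-kato}, applied to the
formal group of $\cG$ over a field of good reduction for $B$.) It follows that
$\psi_\lambda$ vanishes on $L_v$.

The subspaces $L_v$ do not depend on $\lambda$. Projection along them
defines a $k\otimes\Q_p$-linear retraction
$$\rho:\Lie(\cG)\otimes_\Q\Q_p\to k\otimes_\Q\Q_p,$$
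and we have shown that $\psi_\lambda=\lambda_p\circ\rho$. As $\lambda$ was
any anticyclotomic homomorphism, $\rho$ maps $\log\cG(k)^\circ$ into
$k^+\otimes\Q_p$. Now extend scalars along $k^+\otimes\Q_p\to\Qb_p$. We
obtain a retraction of $\Lie(\cG)\otimes_{k^+}\Qb_p$ onto
$k\otimes_{k^+}\Qb_p=\Qb_p^2$ which maps the logarithms of integral points
into the diagonal. The difference of the two coordinates is the linear form
required by Definition \ref{null def}.
\end{proof}


\section{Families of twists}
\label{families}

Let $\Gamma\cong\Z_p^r$ be a quotient of $G_F$, put
$\Lambda=\Z_p[[\Gamma]]$, and let $\widehat\Gamma$ be the group of
characters of $\Gamma$ of finite order. A \emph{flat} of dimension $s$ is a
coset $Z$ of a subgroup $\widehat{\Gamma/\Gamma'}$ with
$\Gamma/\Gamma'\cong\Z_p^s$. We say that $\lambda\in\Hom(\Gamma,\Q_p)$ is
\emph{tangent} to $Z$ if it vanishes on $\Gamma'$. A property holds for
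\emph{almost all} $\chi\in Z$ if it holds outside a finite union of flats of
smaller dimension.

Monsky (\cite{monsky}, Theorem 2.6) proved that the set of zeros in
$\widehat\Gamma$ of an element of $\Lambda$ is a finite union of flats. The
intersection of two flats is also a finite union of flats. Consequently, if
$f\in\Lambda$ does not vanish identically on $Z$, then $\chi(f)\neq0$ for
almost all $\chi\in Z$.

For a complex $C$ of free $\Lambda$-modules, let $C_\chi$ be its base change
along $\chi:\Lambda\to\Q_p(\chi)$. Let $C_{\chi,\lambda}$ be its base change
along $\chi\cdot(1+\eps\lambda):\Lambda\to\Q_p(\chi)[\eps]/(\eps^2)$.

\begin{Lem}\label{generic}
Let $C$ be a bounded complex of free $\Lambda$-modules of finite rank, and
let $Z$ be a flat. For almost all $\chi\in Z$, the map
$H^1(C_{\chi,\lambda})\to H^1(C_\chi)$ is surjective for every $\lambda$
tangent to $Z$.
\end{Lem}
\begin{proof}
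Let $\partial:C^1\to C^2$ be the differential, and let $j$ be the largest
rank of $\chi(\partial)$ for $\chi\in Z$. By Monsky's theorem this rank is
attained for almost all $\chi\in Z$. Fix such a $\chi$. Rescaling $\eps$, we
may assume that $\lambda$ takes values in $\Z_p$.

Let $f$ be a minor of $\partial$ of size $j+1$, and consider its image
under the map $\Lambda\to\Z_p[\chi][[T]]$ given by
$\gamma\mapsto\chi(\gamma)(1+T)^{\lambda(\gamma)}$. Since $f$ vanishes on $Z$
and $\lambda$ is tangent, this power series vanishes at $T=\zeta-1$ for every
$\zeta\in\mu_{p^\infty}$. It is therefore zero. Setting $T=\eps$, we see that
the differential $C^1_{\chi,\lambda}\to C^2_{\chi,\lambda}$ has an invertible
minor of size $j$, and that all of its larger minors vanish. In suitable
bases it is thus diagonal with entries $0$ and $1$, and so every element of
the kernel of $\chi(\partial)$ lifts to its kernel.
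\end{proof}

We will apply this to Galois cohomology by means of \cite{fukaya-kato},
Proposition 1.6.5. Let $G$ be either the absolute Galois group of a $p$-adic
field, or the Galois group of the maximal extension of a totally imaginary
number field unramified outside a finite set of places containing those above
$p$. Let $T$ be a $G$-stable lattice in a $p$-adic representation, and let
$G$ act on $\Lambda$ through a homomorphism $G\to\Gamma$. The cited result
says that $R\Gamma(G,T\otimes\Lambda)$ is represented by a complex $C$ as in
the lemma. It also says that $C_\chi$ and $C_{\chi,\lambda}$ compute the
cohomology of $T\otimes\Q_p(\chi)$ and of $(T\otimes\Q_p(\chi))_\lambda$.

It remains to arrange hypothesis (b) of Theorem \ref{null bound}. Let $F'$
be a finite Galois extension of $\Q$ containing $F$, over which all
homomorphisms between conjugates of $A$ are defined. For $\sigma\in G_\Q$ and
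a function $f$ on $G_F$, we define a function on $G_{F'}$ by
$f^\sigma(x)=f(\sigma^{-1}x\sigma)$.

\begin{Lem}\label{disjoint}
Let $\lambda$ be tangent to a flat $Z$, and suppose that
$\sigma,\sigma'\in G_\Q$ satisfy $\lambda^\sigma\neq\lambda^{\sigma'}$. For
almost all $\chi\in Z$ the following holds. If $\theta$ is a character of
$G_F$ which agrees with $\chi$ on $G_{F'}$, then there is no nonzero
$\Z[\theta]$-linear homomorphism $A_\theta^\sigma\to A_\theta^{\sigma'}$
defined over $F'$.
\end{Lem}
\begin{proof}
Choose $x\in G_{F'}$ with $\lambda^\sigma(x)\neq\lambda^{\sigma'}(x)$, and let
$\gamma\in\Gamma$ be the image of
$(\sigma^{-1}x\sigma)^{-1}(\sigma'^{-1}x\sigma')$. Since
$\lambda(\gamma)\neq0$, the element $\gamma-1$ does not vanish identically
on $Z$. Hence $\chi^{\sigma'}/\chi^\sigma$ is nontrivial for almost all
$\chi\in Z$. The $\Z[\theta]$-linear homomorphisms over $\Qb$ form the free
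$\Z[\theta]$-module $\Hom(A^\sigma,A^{\sigma'})\otimes\Z[\theta]$, and $G_{F'}$
acts on this module through $\chi^{\sigma'}/\chi^\sigma$.
\end{proof}


\section{Growth of Mordell--Weil groups}
\label{growth}

Recall that $A$ is an arbitrary abelian variety of dimension $g$ over a
number field $F$ of degree $d$. The following theorem applies, for example,
to the ray class field of $F$ of conductor $\mathfrak n p^\infty$, for any
nonzero ideal $\mathfrak n$.

\begin{Thm}\label{main}
Let $F_\infty/F$ be an abelian extension with Galois group
$\Delta\times\Gamma$, where $\Delta$ is finite and $\Gamma\cong\Z_p^r$. Then
$$m(A,\theta)\le3gd(3d-2)$$
for all but finitely many characters $\theta$ of $\Gal(F_\infty/F)$ of finite
order.
\end{Thm}
\begin{proof}
Suppose that infinitely many $\theta$ violate the bound. Their restrictions
to $\Gamma$ form an infinite set $\Xi\subset\widehat\Gamma$. Let $Z$ be a flat
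of least dimension for which $Z\cap\Xi$ is infinite. A property which holds
for almost all $\chi\in Z$ then holds for all but finitely many
$\chi\in Z\cap\Xi$. The dimension of $Z$ is positive, and we fix a nonzero
$\lambda$ tangent to it.

Take $F'$ as in Section \ref{families}, large enough that it is totally
imaginary and that $G_{F'}$ has trivial image in $\Delta$. The
$\sigma\in G_\Q$ such that $\lambda^\sigma=\lambda$ on $G_{F'}$ form a
subgroup containing $G_F$. Let $k\subset F$ be its fixed field, and put
$e=[k:\Q]$. By the inflation-restriction sequence, $\lambda$ extends uniquely
to a homomorphism $G_k\to\Q_p$.

Let $\Sigma$ be a finite set of rational primes containing $p$, the primes
ramified in $F'$, and the primes below the places of bad reduction of $A$.
Let $G$ be the Galois group of the maximal extension of $F'$ unramified
outside $\Sigma$. Choose $\chi\in Z\cap\Xi$ which satisfies the conclusion of
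Lemma \ref{generic} for $C=R\Gamma(G,T_pA\otimes\Lambda)$, and the conclusion
of Lemma \ref{disjoint} for each of the finitely many pairs
$\sigma,\sigma'\in G_\Q/G_F$ with distinct restrictions to $k$. Let $\theta$
be a character violating the bound whose restriction to $\Gamma$ is $\chi$,
and put
$$B=\Res_{F/k}A_\theta.$$

The representation $V_pA_\theta^\vee\cong V_pA_\theta$ restricts on $G_{F'}$
to a sum of copies of $T_pA\otimes\Q_p(\chi)$. The Kummer classes of
$A_\theta^\vee(F)$ are unramified outside $\Sigma$. By Lemma \ref{generic}
their restrictions to $F'$ lift to $(V_pA_\theta^\vee)_\lambda$. Applying
corestriction and dividing by $[F':F]$, we see that they already lift over
$F$. Since $\lambda$ is defined on $G_k$, Shapiro's lemma now shows that the
Kummer classes of $B^\vee(k)$ lift to $H^1(k,(V_pB^\vee)_\lambda)$. By
Proposition \ref{lifting}, $B$ is null over $\Q$.

Over $F'$, the conjugate of $B$ by an embedding of $k$ is the product of the
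$A_\theta^\sigma$ with $\sigma\in G_\Q/G_F$ extending that embedding. Thus
Lemma \ref{disjoint} supplies hypothesis (b) of Theorem \ref{null bound}, with
$k_0=\Q$, $k'=F'$ and $\cO=\Z[\theta]$. That theorem gives
$$\rank A_\theta(F)=\rank B(k)\le3e(3e-2)\cdot\frac de\cdot\dim A_\theta.$$
By (\ref{twist}) we obtain $m(A,\theta)\le3gd(3e-2)$. As $e\le d$, this
contradicts the choice of $\theta$.
\end{proof}

\begin{Cor}\label{growth number}
Let $F_\infty/F$ be any $\Z_p$-extension.
\begin{enumerate}
\item We have $\rank A(F_n)\le3gd(3d-2)p^n+O(1)$.
\item Suppose that $A$ has good ordinary reduction above $p$, and that
$\Sha(A/F_n)[p^\infty]$ is finite for all $n$. Then the corank $e_\infty$ of
$\Sel_{p^\infty}(A/F_\infty)$ over $\Z_p[[\Gal(F_\infty/F)]]$ is at most
$3gd(3d-2)$.
\end{enumerate}
\end{Cor}
\begin{proof}
For (a), sum $m(A,\theta)$ over the $p^n$ characters of $\Gal(F_n/F)$. For
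(b), Mazur's control theorem \cite{mazur-towers} shows that
$\Sel_{p^\infty}(A/F_n)$ has $\Z_p$-corank $e_\infty p^n+O(1)$, and by
hypothesis this corank is the rank of $A(F_n)$.
\end{proof}

The term $O(1)$ depends on $A$ and $F_\infty$, and the proof does not make it
effective. In the setting of \cite{howard}, Corollary 4.3, part (b) bounds the
dimension of the common kernel of all the derived heights.

Descent bounds the growth number in terms of the Galois cohomology of
$A[p]$, but such bounds become arbitrarily large as $A$ varies. The weak
Leopoldt conjecture for $V_pA$ would give the bound $gd$. We know of no proof
of that conjecture for a general $\Z_p$-extension, and of no earlier bound
depending only on $g$ and $d$. Mazur \cite{mazur-towers} conjectured that for
ordinary $A$ the growth number in the cyclotomic $\Z_p$-extension is zero.
For modular abelian varieties over abelian extensions of $\Q$ this is a
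theorem of Kato \cite{kato} and Rohrlich \cite{rohrlich}.

Suppose next that $A$ is the base change of an elliptic curve over $\Q$ to an
imaginary quadratic field, with good ordinary reduction at $p$. Mazur's
growth number conjecture (\cite{mazur-icm}, Section 18) predicts that the
growth number is at most $2$, and is zero unless $F_\infty$ is
anticyclotomic. The anticyclotomic case is the subject of the theorems of
Cornut \cite{cornut} and Vatsal \cite{vatsal}. For the remaining
$\Z_p$-extensions the conjecture has been verified under additional hypotheses
on the curve, as in \cite{ghkl,kundu-lei,lim}. Corollary \ref{growth number}
shows that the growth number is at most $24$ for every elliptic curve over
every quadratic field, for all $p$ and all $\Z_p$-extensions.

In the ordinary case the height attached to a suitable $\lambda$ involves only
two embeddings of $F$, and this removes the dependence on $d$. The
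\emph{anticyclotomic tower} of a CM field $F$ is the $\Z_p^{d/2}$-extension
cut out by the anticyclotomic homomorphisms.

\begin{Thm}\label{cm}
Let $F$ be a CM field, and suppose that $A$ has good ordinary reduction at
all primes above $p$. Let $\Gamma\cong\Z_p^r$ be the Galois group of an
extension of $F$ containing the anticyclotomic tower. Then
$m(A,\chi)\le24g$ for almost all $\chi\in\widehat\Gamma$.
\end{Thm}
\begin{proof}
Put $T=T_pA$, and for $v\mid p$ let $T^-$ be its unramified quotient. Let $G$
be the Galois group of the maximal extension of $F$ unramified outside $p$
and the places of bad reduction. Apply Lemma \ref{generic} to
$Z=\widehat\Gamma$ and to a complex representing
$$C=\mathrm{Cone}\Big(R\Gamma(G,T\otimes\Lambda)\to
\bigoplus_{v\mid p}R\Gamma(F_v,T^-\otimes\Lambda)\Big)[-1].$$
Every anticyclotomic $\lambda$ is tangent to $Z$. An isogeny identifies
$U=V_pA_\chi^\vee$ with $T\otimes\Q_p(\chi)$, and by (\ref{ordinary kummer})
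the Kummer classes come from $H^1(C_\chi)$. An element of
$H^1(C_{\chi,\lambda})$ gives a class in $H^1(F,U_\lambda)$ which is trivial
in each $H^1(F_v,U^-_\lambda)$. Proposition \ref{ordinary lifting} therefore
shows that $A_\chi$ is null over $F^+$ for almost all $\chi$.

Now apply Lemma \ref{disjoint} to a nonzero anticyclotomic $\lambda$, with
$\sigma$ the identity and $\sigma'$ a complex conjugation. For almost all
$\chi$ the hypotheses of Theorem \ref{null bound} then hold for $B=A_\chi$,
$k=F$ and $k_0=F^+$. Here $e=2$, and so $\rank A_\chi(F)\le24\dim A_\chi$.
\end{proof}

For the anticyclotomic tower this bound is optimal up to the value of the
constant. Indeed, if $A=E^g$ with $E_{/\Q}$ an elliptic curve satisfying the
Heegner hypothesis for an imaginary quadratic field $F$, then Cornut's
theorem \cite{cornut} gives $m(A,\chi)\ge g$ for all but finitely many $\chi$.

When the cyclotomic direction is included the generic multiplicity should be
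zero. Because the bound of Theorem \ref{cm} does not grow with the field, it
can be played against a divisibility.

\begin{Thm}\label{cotorsion}
Let $A$ be an abelian variety of dimension $g$ over a CM field $K$, with good
ordinary reduction at all primes above $p$. Let $F$ be a layer of the
cyclotomic $\Z_p$-extension of $K$ with $[F:K]>24g$, let $\tilde F$ be the
compositum of all $\Z_p$-extensions of $F$, and put $\Gamma=\Gal(\tilde F/F)$.
Assume that $\Sha(A/L)[p^\infty]$ is finite for every finite extension $L$ of
$F$ in $\tilde F$. Then
\begin{enumerate}
\item $m(A,\chi)=0$ for almost all $\chi\in\widehat\Gamma$,
\item for every nonzero $\lambda$ outside a finite union of hyperplanes in
$\Hom(\Gamma,\Q_p)$, the Selmer group of $A$ over the $\Z_p$-extension cut out
by $\lambda$ is cotorsion, and the rank of $A$ is bounded in its layers.
\end{enumerate}
\end{Thm}
\begin{proof}
The field $F$ is again CM. Let $C$ be the complex used in the proof of Theorem
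\ref{cm}, and let $s$ be the $\Lambda$-rank of $H^1(C)$. For almost all $\chi$
each differential of $C_\chi$ has the same rank as the corresponding
differential of $C$, and so $H^1(C_\chi)$ has dimension $s$ over $\Q_p(\chi)$.
Recall that $H^0(F_v,U^-)=0$ for $v\mid p$, and note that $H^1(F_v,U)=0$ for
$v\nmid p$. Together with (\ref{ordinary kummer}), this identifies
$H^1(C_\chi)$ with the compact $p$-adic Selmer group of $A_\chi$ tensored
with $\Q_p$. By the hypothesis on $\Sha$ its dimension is $m(A,\chi)$.
Theorem \ref{cm} now gives $s\le24g$.

We claim that $[F:K]$ divides $s$. The extension $\tilde F/K$ is Galois, with
pro-$p$ Galois group $\Pi$. An element of $\Pi$ of finite order acts
trivially on the cyclotomic $\Z_p$-extension of $K$, hence lies in $\Gamma$,
and hence is trivial. The Iwasawa algebra of a torsion-free $p$-adic analytic
pro-$p$ group has no zero divisors \cite{neumann}. Inverting the nonzero
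elements of the central subring $\Lambda^\Pi$ of $\Z_p[[\Pi]]$ therefore
produces a division algebra $\mathcal D$. It contains the fraction field
$\mathcal K$ of $\Lambda$, and has dimension $[\Pi:\Gamma]=[F:K]$ over
$\mathcal K$. By Shapiro's lemma
$$H^1(C)=\varprojlim_L\ \ker\Big(H^1(G(L),T)\to
\bigoplus_{w\mid p}H^1(L_w,T^-)\Big),$$
where $G(L)\subset G$ is the subgroup fixing $L$. Since $A$ is defined over
$K$, this is a $\Z_p[[\Pi]]$-module. Thus $H^1(C)\otimes_\Lambda\mathcal K$ is
a vector space over $\mathcal D$, which proves the claim.

As $[F:K]>24g$ we must have $s=0$, and (a) follows. The characters with
$H^1(C_\chi)\neq0$ lie in finitely many sets of the form
$\{\chi\mid\chi(\gamma_j)=\zeta_j\}$, with $1\neq\gamma_j\in\Gamma$. If
$\lambda(\gamma_j)\neq0$ for every $j$, only finitely many characters of the
$\Z_p$-extension cut out by $\lambda$ lie in these sets. The Selmer coranks
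in its layers are then bounded, and (b) follows from Mazur's control theorem.
\end{proof}

For an elliptic curve and $p\ge29$ one may take $F$ to be the first
cyclotomic layer of $K$. The argument does not determine the exceptional
hyperplanes. In particular it leaves open whether the cyclotomic
$\Z_p$-extension avoids them, as Mazur's conjecture would suggest.


\end{document}
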